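\documentclass[reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Hilb}{Hilb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{hyp}[lem]{Hypothesis}
\newtheorem{remk}{Remark}

\begin{document}

\title[A Guralnick--Thompson theorem for gonality]{A Guralnick--Thompson theorem for gonality\\ and applications}
\author{Claude}
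\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be an indecomposable cover of complex curves of large degree $n$. We prove that the gonality of $X$ is at least $n^c$, for an absolute constant $c>0$, unless the monodromy group of $f$ lies in one of four explicit families, each of which occurs with $X=\PP^1$. Nothing is assumed about $Y$, the branch locus, or the order or rank of the group. It follows that only finitely many non-alternating nonabelian simple groups are composition factors of monodromy groups of covers by curves of bounded gonality. This strengthens the Guralnick--Thompson conjecture, proved by Frohardt and Magaard, and gives a new proof of it. We also deduce a finiteness form of Hilbert's irreducibility theorem for points of bounded degree, with no condition on the branch points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

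\section{Introduction}

Let $f:X\to Y$ be a cover of degree $n$ of smooth connected projective complex curves. Its \emph{monodromy group} $\Mon(f)$ is the Galois group of the normal closure of $\C(X)/\C(Y)$, viewed as a transitive permutation group of degree $n$. The cover is \emph{indecomposable} if this extension has no proper intermediate fields, or equivalently if $\Mon(f)$ is primitive.

Guralnick and Thompson \cite{GT} conjectured that, for $X$ of fixed genus, only finitely many simple groups other than cyclic and alternating groups occur as composition factors of $\Mon(f)$. This conjecture has been one of the main reasons for studying fixed point ratios of primitive groups, because these ratios control the terms in the Riemann--Hurwitz formula. After work of many authors, including Aschbacher \cite{Asch}, Liebeck and Saxl \cite{LS} and Liebeck and Shalev \cite{LSh}, it was proved by Frohardt and Magaard \cite{FM}, who handled the subspace actions of classical groups of large rank. Neftin and Zieve \cite{NZ,NZ2} then dealt with alternating groups and groups of product type, and so determined all indecomposable covers of bounded genus and large degree whose monodromy group is not $A_n$ or $S_n$.

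For many purposes the relevant invariant of $X$ is its \emph{gonality} $\gon(X)$, the least degree of a nonconstant rational function on $X$. For example, by theorems of Faltings and Frey \cite{Frey}, a curve over a number field with gonality greater than $2d$ has only finitely many points of degree at most $d$. We have $\gon(X)\leqs (g(X)+3)/2$, where $g(X)$ is the genus, but curves of gonality $2$ exist in every positive genus. Moreover, the gonality is not determined by the branch cycles of $f$, so it cannot be computed from fixed point ratios.

Two general methods for bounding it have been developed. The first is spectral. Extending work of Zograf and Abramovich \cite{Ab} on modular curves, Ellenberg, Hall and Kowalski \cite{EHK} obtain almost linear lower bounds when $Y$ and the branch locus are fixed and the associated Schreier graphs have suitable expansion. They verify the latter condition for families of linear groups of bounded dimension. The second method uses the Castelnuovo--Severi inequality (see \cite{CT,Po}). Kadets and Neftin \cite{KN} have recently combined it with the bounds of Burness and Guralnick \cite{BG} on fixed point ratios and the minimal index of a primitive group. Their estimates grow with the number of branch points, so they give little information when this number is small.

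Our main result applies to every indecomposable cover.

\begin{theorem}\label{t:main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $f:X\to Y$ be an indecomposable cover of degree $n\geqs n_0$ and set $G=\Mon(f)$. Then either
\[
\gon(X)\geqs n^c,
\]
or one of the following holds (up to permutation isomorphism):
\begin{itemize}
\item[(i)] $G=A_n$ or $S_n$.
\item[(ii)] $G=A_\ell$ or $S_\ell$, acting on $2$-element subsets, and $n=\binom{\ell}{2}$.
\item[(iii)] $(A_\ell)^2\leqs G\leqs S_\ell\wr S_2$, in the product action, and $n=\ell^2$.
\item[(iv)] $G=(C_p)^i{:}C_k$ and $n=p^i$, where $p$ is prime, $i\leqs 2$ and $k\in\{1,2,3,4,6\}$.
\end{itemize}
\end{theorem}

We will call the primitive groups in (i)--(iv) \emph{exceptional}.

\begin{remk}\label{r:main}
We make several comments on Theorem \ref{t:main}.
\begin{itemize}
\item[(a)] Each of the four families occurs with $X=\PP^1$ for infinitely many $n$ (see \cite{NZ,NZ2}), so none can be omitted.
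\item[(b)] The theorem recovers the list of groups in \cite[Theorem 1.1]{NZ}, under the weaker hypothesis of bounded gonality. It does not recover the ramification types found there, nor the linear genus bounds in \cite{FM}. Our proof uses neither paper.
\item[(c)] We do not compute $c$, but it cannot exceed $1/3$. Indeed, $x^\ell+tx+t$ has Galois group $S_\ell$ over $\C(t)$. An ordered triple of its roots is determined by the point $(x_1:x_2:x_3)$, and the sum of all monomials of degree $\ell-2$ vanishes at this point. So the associated cover of degree $\binom{\ell}{3}$ has gonality less than $\ell$. Proposition \ref{p:cameron} shows that $1/3$ is the correct exponent for groups of this kind.
\item[(d)] In terms of polynomials, if $P\in\C[x,t]$ is irreducible of degree $n\geqs n_0$ in $x$ and of degree less than $n^c$ in $t$, then its Galois group over $\C(t)$ is imprimitive or exceptional.
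\item[(e)] The statement is false in characteristic $p$, where ${\rm PGL}_d(p)$ occurs in genus zero \cite{Abh}.
\end{itemize}
\end{remk}

For a nonabelian finite simple group $T$, let $P(T)$ be the least index of a proper subgroup. The next result contains the Guralnick--Thompson conjecture.

\begin{corol}\label{c:gt}
There is an absolute constant $C$ such that if $f:X\to Y$ is any cover and $T$ is a composition factor of $\Mon(f)$, then $T$ is cyclic or alternating, or $P(T)\leqs C\gon(X)^C$.
\end{corol}

Our second application is arithmetic. Let $Z\to Y$ be a Galois cover of geometrically connected curves over a number field $k$, with group $G$. For $y\in Y(\bar k)$ outside the branch locus, let $D_y\leqs G$ be the Galois group over $k(y)$ of the fibre above $y$, which is defined up to conjugacy.

\begin{theorem}\label{t:hit}
There is an absolute constant $C$ such that, for every such cover and every $d\geqs 1$, the following hold for all but finitely many $y$ with $[k(y):k]\leqs d$.
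\begin{itemize}
\item[(i)] Let $M_1/M_2$ be a chief factor of $G$ which is a power of a nonabelian non-alternating simple group $T$ with $P(T)>Cd^C$. Then $M_1\leqs D_yM_2$. In particular, $D_y=G$ if $G=T$.
\item[(ii)] If $G=A_\ell$ or $S_\ell$ with $\ell>Cd^C$, then $D_y$ contains a conjugate of $A_{\ell-2}$.
\end{itemize}
\end{theorem}

The corresponding results in \cite{KN} require the number of branch points to exceed a multiple of $d$, while the thresholds in \cite{EHK} depend on the family of covers.

Let us outline the proof of Theorem \ref{t:main}. A function of small degree on $X$ has $n$ conjugates, and we study the polynomial relations between them. In Section \ref{s:sub} we use the Castelnuovo--Severi inequality to dispose of groups with a small subdegree. Together with the O'Nan--Scott theorem, this leaves the groups of order $n^{O(1)}$, the affine groups, and the classical groups acting on points. In Section \ref{s:class} we consider a variety $W$ cut out by the relations of low degree and we show that its dimension is bounded. For affine and classical groups of large rank, the reason is that a finite projective plane cannot be embedded in a projective plane of characteristic zero. In Section \ref{s:proof} we show that $G$ acts birationally on $W$, and we obtain a contradiction by cutting $W$ down to a curve and to a surface. The applications are proved in Section \ref{s:appl}. The classification of finite simple groups enters only through Proposition \ref{p:reduce}.

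Several of the ideas have precedents. The Castelnuovo--Severi inequality is applied along towers of curves in \cite{CT,KN,NZ,Po}. Amoroso and David \cite{AD} use many conjugates of an algebraic number to produce relations of low degree. Passing to a range of degrees in which the dimension of a zero set is constant is a standard device in the polynomial method (see \cite{CP,Wa}), and projective planes formed by algebraic dependence are studied in \cite{EH}.

\section{Preliminaries}\label{s:prel}

\subsection{Models}
Let $G\leqs{\rm Sym}(\Om)$ be a primitive group of degree $n$ with point stabilizer $H$. For $\Delta\subseteq\Om$, let $G_{(\Delta)}$ be the pointwise stabilizer and set $\iota(\Delta)=|G:G_{(\Delta)}|$.

\begin{defn}
A \emph{model} for $G$ is a curve $Z$ of genus at least $2$ with a faithful action of $G$, together with distinct functions $h_\omega$ $(\omega\in\Om)$ that generate $K=\C(Z)$ and satisfy $h_\omega^\sigma=h_{\omega^\sigma}$ for all $\sigma\in G$. Its \emph{weight} is $\gamma=[K^{G_\omega}:\C(h_\omega)]$.
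\end{defn}

In a model, each $h_\omega$ has degree $\delta=\gamma|H|$ on $Z$, and Hurwitz's theorem gives
\begin{equation}\label{e:hur}
|G|<84\,g(Z).
\end{equation}

\begin{lem}\label{l:model}
Let $f:X\to Y$ be indecomposable of degree $n>60$, with $\gon(X)<n$. Then $G=\Mon(f)$ is as in Theorem \ref{t:main}(iv), or $G$ has a model of weight at most $\gon(X)$.
\end{lem}

\begin{proof}
Let $h\in\C(X)$ have degree $\gon(X)$. Then $h\notin\C(Y)$, so the stabilizer of $h$ in $G$ is the maximal subgroup $H$. Hence $h$ has $n$ distinct conjugates $h_\omega$, and $G$ acts faithfully on the field $K$ they generate. Since $K^H\subseteq\C(X)$, we have $[K^H:\C(h)]\leqs\gon(X)$. This gives the required model unless $K$ has genus $0$ or $1$. In that case, as $|G|>60$, there is an abelian normal subgroup $T\ne 1$ of $G$ with at most two generators such that $G/T$ is cyclic of order $1,2,3,4$ or $6$. By primitivity, $T$ is regular and elementary abelian, so (iv) holds.
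\end{proof}

Fix a model. A \emph{relation} on $\Delta\subseteq\Om$ is a nonzero complex polynomial $P$ in variables indexed by $\Delta$ which vanishes at $h_\Delta=(h_\omega)_{\omega\in\Delta}$. The degree of a polynomial always means its total degree.

\begin{lem}\label{l:rel}
Let $\Delta\subseteq\Om$ have size $s$ and let $D$ be a positive integer.
\begin{itemize}
\item[(i)] If $D^{s-1}>s\cdot s!\cdot\gamma\,\iota(\Delta)/n$, then there is a relation on $\Delta$ of degree at most $D$.
\item[(ii)] If there is a relation on $\Delta$ of degree at most $D$, then $\iota(\Delta)\leqs Dn^{s-1}$.
\end{itemize}
\end{lem}

\begin{proof}
On the curve $Z/G_{(\Delta)}$, each $h_\omega$ with $\omega\in\Delta$ has degree $\gamma\iota(\Delta)/n$. The monomials of degree at most $D$ in these functions therefore lie in a Riemann--Roch space of dimension at most $sD\gamma\iota(\Delta)/n+1$. There are $\binom{D+s}{s}\geqs D^s/s!+1$ such monomials, and (i) follows.

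For (ii), we may assume that no proper subset of $\Delta$ has a relation of degree at most $D$. Fix $\omega\in\Delta$ and put $\Delta'=\Delta\setminus\{\omega\}$. Then $h_\omega$ is a root of a nonzero polynomial of degree at most $D$ over $\C(h_{\Delta'})$. So the $G_{(\Delta')}$-orbit of $\omega$ has length at most $D$.
\end{proof}

\subsection{Hilbert functions}
For a closed subset $W\subseteq\A^N$, let $\Hilb(W,m)$ be the dimension of the space of functions on $W$ given by polynomials of degree at most $m$. The degree of $W$ is the sum of the degrees of its components. Part (i) of the next lemma is a theorem of Chardin \cite{Ch}. Part (ii) is a form of a theorem of Chardin and Philippon \cite{CP}, and we include a proof.

\begin{lem}\label{l:hilb}
Let $W\subseteq\A^N$ be a closed subset of pure dimension $j\geqs 1$ over $\C$.
\begin{itemize}
\item[(i)] $\Hilb(W,m)\leqs\deg W\cdot\binom{m+j}{j}$ for all $m\geqs 1$.
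\item[(ii)] Suppose that $W$ is a union of irreducible components of the zero set $V$ of some polynomials of degree at most $D$. Then $\Hilb(W,m)\geqs\deg W\cdot\binom{m-ND+j}{j}$ for all $m\geqs ND$.
\item[(iii)] If $W$ is an irreducible curve as in (ii), then its geometric genus is at most $ND\deg W$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Sigma$ be a finite set of isolated common zeros of some polynomials of degree at most $D$. We claim that every function on $\Sigma$ is given by a polynomial of degree at most $ND$. By taking general linear combinations, we may assume that there are $N$ polynomials, defining a map $P=(P_1,\dots,P_N)$. Write
\[
P_i(x)-P_i(y)=\sum_k P_{ik}(x,y)(x_k-y_k),\qquad R(x,y)=\det(P_{ik}(x,y)),
\]
with $\deg P_{ik}<D$. Then $R(y,y)$ is the Jacobian $J(y)$ of $P$, and $R(x,y)=0$ if $P(x)=P(y)$ and $x\neq y$. Choose disjoint neighbourhoods $U_a$ of the points $a\in\Sigma$, each mapped by $P$ as a finite branched cover onto a small ball about $0$. For a regular value $t$ in this ball, the polynomial
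\[
Q_t(x)=\sum_{y\in U_a,\;P(y)=t}\frac{R(x,y)}{J(y)}
\]
is $1$ on $P^{-1}(t)\cap U_a$ and $0$ on the rest of $P^{-1}(t)$. Its coefficients extend holomorphically to $t=0$, since the trace of a holomorphic $N$-form under a finite map is holomorphic \cite[Section 5.1]{GH}. The limit $Q_0$ is $1$ at $a$ and $0$ on $\Sigma\setminus\{a\}$, which proves the claim.

Now let $\pi:\A^N\to\A^j$ be a general linear map. A general fibre of $\pi$ meets $W$ in $\deg W$ points, and these are isolated in its intersection with $V$. By the claim, there are $\deg W$ polynomials of degree at most $ND$ that are linearly independent on these points. They remain so on nearby fibres, and hence they are linearly independent on $W$ over $\C[\pi_1,\dots,\pi_j]$. This proves (ii). In (iii), put $e=\deg W$ and let $g$ be the genus. For large $m$, part (ii) and Riemann--Roch give $e(m-ND+1)\leqs me+1-g$, and the result follows.
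\end{proof}

\subsection{Surfaces}

\begin{lem}\label{l:surf}
There is an absolute constant $J$ with the following property. Let $S$ be a smooth projective complex surface with two algebraically independent rational functions, each of whose general fibres has components of geometric genus at most $1$. Then every finite group $\Gamma$ of birational automorphisms of $S$ has a nilpotent subgroup of class at most $2$ and index at most $J$.
\end{lem}

\begin{proof}
By blowing up and taking Stein factorizations, we may assume that $S$ has two distinct fibrations whose general fibres have genus at most $1$. Such a fibre is nef and has nonpositive intersection with $K_S$, so it is contracted by every pluricanonical map. These maps are therefore constant, and $S$ has Kodaira dimension at most $0$. We now apply the classification of surfaces \cite{BHPV}.

If $S$ is rational, then $\Gamma$ has an abelian subgroup of bounded index by \cite[Theorem 5.3]{Se}. If the Kodaira dimension is $0$, then $\Gamma$ acts biregularly on the minimal model, and a finite extension of $\Gamma$ acts on its canonical \'etale cover, which is a K3 surface or an abelian surface. The integral cohomology of this cover is free of rank at most $24$, so by Minkowski's theorem a subgroup of bounded index acts trivially on it. Such a subgroup is trivial for a K3 surface and consists of translations for an abelian surface.

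Finally, suppose that $S$ is ruled over a curve $B$ of positive genus. The fibres of one of the two fibrations dominate $B$, so $B$ is elliptic. The group $\Gamma$ acts on $B$ with kernel $\Gamma_0\leqs{\rm PGL}_2(\C(B))$, and after passing to a subgroup of index at most $6$ we may assume that $\Gamma/\Gamma_0$ is abelian with two generators. Now $\Gamma_0$ is cyclic, dihedral or of order at most $60$. So it has a characteristic cyclic subgroup $\la z\ra$ of index at most $60$, with $z=1$ in the last case. The value of ${\rm tr}^2/\det$ at $z$ lies in $\C$ and is thus preserved by conjugation in $\Gamma$. Hence every conjugate of $z$ is $z^{\pm1}$. Passing again to a subgroup of bounded index, which contains $z$, we may assume that $\Gamma$ centralizes both $\la z\ra$ and $\Gamma_0/\la z\ra$. Let $u=|\Gamma_0:\la z\ra|$ and let $\sigma,\tau$ generate $\Gamma$ modulo $\Gamma_0$. Then $\la\sigma^u,\tau,\Gamma_0\ra$ has index at most $u$ and is abelian modulo the central subgroup $\la z\ra$.
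\end{proof}

\section{Groups with a small subdegree}\label{s:sub}

In this section we prove an inequality relating the weight of a model to the subdegrees of $G$, and we use it to reduce Theorem \ref{t:main} to three cases. Let $m$ be the least length of an orbit of $G_\omega$ on $\Om\setminus\{\omega\}$. Note that every $G$-invariant graph on $\Om$ with at least one edge has valency at least $m$.

\begin{prop}\label{p:sub}
If $G$ has a model of weight $\gamma$, then $n<84\,\gamma m(\gamma+\log_2|G|)$.
\end{prop}

\begin{proof}
By primitivity, an orbital digraph of out-valency $m$ is strongly connected. So we can list $\Om$ as $\omega_1,\dots,\omega_n$ in such a way that each point after the first is an out-neighbour of an earlier one. Let $G_i$ be the pointwise stabilizer of $\omega_1,\dots,\omega_i$ and put
\[
F_i=\C(h_{\omega_1},\dots,h_{\omega_i}),\qquad K_i=K^{G_i},\qquad e_i=[K_i:F_i].
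\]
For $i\geqs 2$, set $n_i=|G_{i-1}:G_i|\leqs m$ and $m_i=[F_i:F_{i-1}]$.

Let $g_i$ be the genus of $F_i$, so $g_1=0$ and $g_n=g(Z)$. The function $h_{\omega_i}$ has degree $\delta/[K:F_i]$ in $F_i$. Hence the Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{St} gives
\[
[K:F_i]\,g_i\leqs[K:F_{i-1}]\,g_{i-1}+(m_i-1)\delta,
\]
and thus $g(Z)\leqs\delta\sum_i(m_i-1)$.

Since $K_i=K_{i-1}F_i$, the ratios $r_i=e_{i-1}/e_i$ are at least $1$. Their product is $e_1/e_n=\gamma$, so $\sum_i(r_i-1)\leqs\gamma-1$. Also $m_i=n_ir_i$, and $n_i>1$ for at most $\log_2|G|$ values of $i$. Therefore
\[
\sum_i(m_i-1)=\sum_i(n_i-1)+\sum_i n_i(r_i-1)\leqs m(\log_2|G|+\gamma).
\]
The result now follows from \eqref{e:hur}, since $\delta=\gamma|G|/n$.
\end{proof}

We say that $G$ is a \emph{Cameron group} if $(A_\ell)^t\leqs G\leqs S_\ell\wr S_t$, in the product action on $t$-tuples of $k$-element subsets of $\{1,\dots,\ell\}$, where $1\leqs k\leqs\ell/2$. Those with $kt\leqs 2$ are the groups in parts (i)--(iii) of Theorem \ref{t:main}.

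\begin{prop}\label{p:cameron}
A model for a Cameron group with $kt\geqs 3$ has weight at least $n^{1/3-o(1)}$.
\end{prop}

\begin{proof}
We have $n\geqs(\ell/k)^{kt}\geqs 2^{kt}$, so $kt\leqs\log_2n$ and $\ell\leqs n^{1/3}\log_2n$. Exchanging one element of one of the $t$ subsets defines an invariant graph of valency at most $tk\ell$. So both $m$ and $\log_2|G|$ are at most $n^{1/3+o(1)}$, and Proposition \ref{p:sub} applies.
\end{proof}

Suppose that Theorem \ref{t:main} is false. By Lemma \ref{l:model}, the following then holds, and we assume it until the end of Section \ref{s:proof}.

\begin{hyp}\label{h:seq}
There is a sequence of non-exceptional primitive groups $G$, each with a model, such that $n\to\infty$ and $\gamma=n^{o(1)}$.
\end{hyp}

All asymptotic notation refers to this sequence. We will pass to subsequences and assume that $n$ is large without further comment.

\begin{prop}\label{p:reduce}
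We have $\log|G|=O(\log^2n)$, and we may assume that one of the following holds:
\begin{itemize}
\item[(a)] $|G|\leqs n^{O(1)}$.
\item[(b)] $G$ is an affine group with socle $(\F_q)^d$, where $q$ is prime and $d\to\infty$.
\item[(c)] $G$ is an almost simple classical group with socle $G_0$ and natural module $V=(\F_q)^d$, where $d\to\infty$. Moreover, $\Om$ is a $G_0$-orbit of $1$-spaces, or $G_0={\rm Sp}_d(q)$ with $q$ even and $\Om$ is a $G_0$-orbit of quadratic forms polarizing to the symplectic form.
\end{itemize}
In (b) and (c) we have $q=n^{o(1)}$.
\end{prop}

\begin{proof}
By Proposition \ref{p:cameron}, $G$ is not a Cameron group. A theorem of Mar\'oti \cite[Theorem 1.1]{Ma} then gives $|G|<n^{1+\log_2n}$, and Proposition \ref{p:sub} yields
\begin{equation}\label{e:dense}
m=n^{1-o(1)}.
\end{equation}
We may assume that $\log|G|/\log n\to\infty$, since otherwise (a) holds. We consider the cases of the O'Nan--Scott theorem in turn.

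If $G$ is of product type or a twisted wreath product, then it preserves a Hamming graph on $\Om=\Gamma^t$ with $t\geqs 2$. So $m\leqs t|\Gamma|\leqs n^{1/2+o(1)}$, contrary to \eqref{e:dense}. Next suppose that $G$ is of diagonal type with socle $T^t$, so $n=|T|^{t-1}$. If $t=2$, then $|G|\leqs 2|T||{\rm Aut}(T)|\leqs 2n^3$. If $t\geqs3$, join two cosets of the diagonal subgroup when they have representatives differing in a single coordinate. This gives $m\leqs t|T|\leqs n^{1/2+o(1)}$. If $G$ is affine, then $n=q^d$ and $|G|\leqs n^{d+1}$, so (b) holds.

Now assume that $G$ is almost simple. By \cite{BLS}, either $|G|\leqs n^7$, or $G_0$ is an alternating group acting on subsets or partitions, or $G$ is a classical group in a subspace action (see \cite[Definition 4.1]{BG}). The actions on subsets are Cameron groups. For partitions of an $\ell$-set into $b$ parts of size $a$, we have $n\geqs(b!)^{a-1}\geqs2^{\ell/4}$. Applying transpositions shows that $m\leqs\ell^2$, which contradicts \eqref{e:dense}.

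So $G$ is classical in a subspace action, and $d\to\infty$ because bounded $d$ would give (a). Here $q$ is the order of the field underlying $V$, so it is a square in the unitary case. For the action on quadratic forms, $n\geqs q^d/4$ and (c) holds. Otherwise, by the degree formulae in \cite[Section 5]{BG}, there are two possibilities:
\begin{itemize}
\item $\Om$ is an orbit of $e$-spaces with $e\leqs d/2$, and $n\geqs\frac14q^{e(2d-3e-1)/2}$.
\item $G_0$ is linear, $\Om$ is an orbit of pairs of subspaces of dimensions $e$ and $d-e$ with $e<d/2$, and $n\geqs q^{e(2d-3e)}$.
\end{itemize}
The long root elements of $G_0$ form a $G$-invariant generating set of size at most $q^{2d}$. Joining each point of $\Om$ to its images under these elements, we get $m\leqs q^{2d}$. For subspaces with $e\geqs3$, and for pairs with $e\geqs 2$, we have $n\geqs q^{3d-17}$, which contradicts \eqref{e:dense}.

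For $2$-spaces, and for pairs with $e=1$, we have $n\geqs q^{2d-9}$. Join two $2$-spaces if they share a $1$-space, and two pairs if they share a member. These graphs have edges since $n>q^d$, and their valency is at most $(q+1)q^d$. Again this contradicts \eqref{e:dense}. We are left with $1$-spaces, so (c) holds and $n\geqs q^{d-2}/4$.
\end{proof}

\section{Affine and classical groups}\label{s:class}

Here we introduce the varieties cut out by relations of low degree, and we bound their dimension. The bound is easy in case (a) of Proposition \ref{p:reduce}, so the main work concerns cases (b) and (c).

\subsection{Envelopes}

\begin{lem}\label{l:coords}
There are points $\omega_1,\dots,\omega_N\in\Om$ with $N=O(\log^2n)$, and polynomials $A_\omega,B_\omega\in\C[x_1,\dots,x_N]$ of degree at most $N$, such that
\[
B_\omega(\mathbf h)\neq0,\qquad h_\omega=A_\omega(\mathbf h)/B_\omega(\mathbf h)
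\]
for all $\omega\in\Om$, where $\mathbf h=(h_{\omega_1},\dots,h_{\omega_N})$.
\end{lem}

\begin{proof}
Put $L_0=\C\subseteq K$. Given $L_{i-1}$, choose $\omega_i$ with $L_{i-1}\cap h_{\omega_i}L_{i-1}=0$ if this is possible (repetitions are allowed), and set $L_i=L_{i-1}\oplus h_{\omega_i}L_{i-1}$. Then $L_i$ has dimension $2^i$, and it lies in the Riemann--Roch space of an effective divisor of degree $i\delta$. So $2^i\leqs i\delta+1$, and the process stops after $N=O(\log\delta)=O(\log^2n)$ steps. At that point every $h_\omega$ is a quotient of two nonzero elements of $L_N$.
\end{proof}

Let $Z_0\subseteq\A^N$ be the closure of the image of $\mathbf h$. This curve is birational to $Z$, and
\begin{equation}\label{e:z0}
\deg Z_0\leqs N\delta,\qquad \Hilb(Z_0,D)\leqs DN\delta+1.
\end{equation}
For an integer $D>N$, let $V_D$ be the common zero set of all polynomials of degree at most $D$ that vanish on $Z_0$.

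\begin{defn}
A \emph{$D$-envelope} is an irreducible closed subvariety $W$ with $Z_0\subseteq W\subseteq V_D$.
\end{defn}

For a $D$-envelope $W$, we define $\xi_\omega=A_\omega/B_\omega\in\C(W)$. This function is regular at the generic point of $Z_0$ and it restricts to $h_\omega$ on $Z_0$. Since $x_iB_{\omega_i}-A_{\omega_i}$ vanishes on $Z_0$, we have $\xi_{\omega_i}=x_i$ on $W$. In particular, the $\xi_\omega$ generate $\C(W)$.

\begin{lem}\label{l:transfer}
Let $W$ be a $D$-envelope, let $\Delta$ be an $s$-tuple of points of $\Om$ and let $P$ be a polynomial in $s$ variables. If $P(\xi_\Delta)=0$, then $P(h_\Delta)=0$. The converse holds if $sN\deg P\leqs D$.
\end{lem}

\begin{proof}
The first assertion follows by restriction to $Z_0$. For the converse, substitute the quotients $A_\omega/B_\omega$ into $P$ and clear denominators. This gives a polynomial of degree at most $sN\deg P$ vanishing on $Z_0$, and hence on $W$.
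\end{proof}

The \emph{rank} of $\Delta\subseteq\Om$ (with respect to $W$) is the transcendence degree of $\C(\xi_\Delta)$, and $\Delta$ is \emph{independent} if its rank is $|\Delta|$. This defines a matroid on $\Om$ of rank $\dim W$.

\subsection{Bounding the dimension}
Set $\e_0=10^{-3}$ and $D_0=\lfloor n^{1-\e_0}\rfloor$.

\begin{lem}\label{l:affine}
In cases (b) and (c) of Proposition \ref{p:reduce}, we can identify $\Om$ with a set of $1$-spaces in an $\F_q$-vector space $V'$, on which $G$ acts through ${\rm P\Gamma L}(V')$, so that the following holds. If $U$ is a $10$-dimensional subspace spanned by points of $\Om$, then $U$ contains a $3$-dimensional subspace $U_0$ and a vector $a\notin U_0$ such that $\la a+u\ra\in\Om$ for all $u\in U_0$.
\end{lem}

\begin{proof}
In case (b), take $V'=(\F_q)^d\oplus\F_q$ and $\Om=\{\la(v,1)\ra\}$. Choose any $a\in U$ with $\la a\ra\in\Om$, and any $3$-space $U_0$ in $U\cap(\F_q)^d$.

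For a classical group acting on $1$-spaces, take $V'=V$. In the linear and symplectic cases $\Om$ contains every $1$-space, and there is nothing to prove. In the other cases, recall that a quadratic or hermitian space of dimension at least $3$ over a finite field has a nonzero singular vector. By induction, one of dimension at least $7$ has a totally singular $3$-space. Choose $a\in U$ with $\la a\ra\in\Om$. Then $U\cap a^\perp$ has an $8$-dimensional subspace not containing $a$, and we take $U_0$ to be a totally singular $3$-space in it. Each $a+u$ has the same norm as $a$, so $\la a+u\ra\in\Om$ by Witt's lemma.

Finally, suppose that $\Om$ is an orbit of quadratic forms polarizing to the symplectic form $\beta$. Let $V'$ be the space of quadratic forms whose polar form is a scalar multiple of $\beta$. The map $v\mapsto\beta(v,\cdot)^2$ is a semilinear bijection from $V$ onto the hyperplane $V_0'$ of forms with zero polar form. Choose $a=Q\in\Om$ lying in $U$. The preimage of $U\cap V_0'$ in $V$ has dimension $9$, so it contains a $3$-space on which $Q$ vanishes. Let $U_0$ be the image of this $3$-space. If $Q(v)=0$, then the transvection $y\mapsto y+\beta(y,v)v$ sends $Q$ to $Q+\beta(v,\cdot)^2$, and the result follows.
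\end{proof}

\begin{prop}\label{p:dim}
There is a constant $j_0$, independent of $n$, such that every $D_0$-envelope has dimension at most $j_0$.
\end{prop}

\begin{proof}
Let $W$ be a $D_0$-envelope and let $\Sigma$ be an independent set of fixed size $s\geqs2$. By Lemma \ref{l:transfer}, there is no relation on $\Sigma$ of degree at most $D_0/(sN)$. Since $N$ and $\gamma$ are $n^{o(1)}$, Lemma \ref{l:rel}(i) gives
\begin{equation}\label{e:large}
\iota(\Sigma)\geqs n^{s(1-\e_0)}.
\end{equation}
As $\iota(\Sigma)\leqs|G|$, this proves the proposition in case (a) of Proposition \ref{p:reduce}.

In cases (b) and (c), we claim that $\dim W\leqs 9$. Suppose that $\Sigma$ is independent of size $10$. With the identification in Lemma \ref{l:affine}, let $U$ be the span of $\Sigma$ and let $\Om_U$ be the set of points of $\Om$ in $U$. Put $\kappa=|{\rm P\Gamma L}_{10}(q)|=n^{o(1)}$. If $\Delta,\Delta'\subseteq\Om_U$ span the same subspace, then $G_{(\Delta)}$ stabilizes it and induces at most $\kappa$ permutations of its points. Hence
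\begin{equation}\label{e:span}
\iota(\Delta')\leqs\kappa\,\iota(\Delta).
\end{equation}
Taking $\Delta'=\Sigma$ and $\Delta\subseteq\Sigma$ a basis of $U$, we deduce from \eqref{e:large} that $\dim U=10$.

Let $\Delta\subseteq\Om_U$ be linearly independent of size $r$. By extending it to a basis of $U$ with points of $\Sigma$, we see from \eqref{e:large} and \eqref{e:span} that $\iota(\Delta)\geqs n^{r-11\e_0}$. So by Lemma \ref{l:rel}(ii), there is no relation on $\Delta$ of degree at most $n^{0.95}$.

Now let $\omega\in\Om_U\setminus\Delta$ lie in the span of $\Delta$. Then $\iota(\Delta\cup\{\omega\})\leqs\kappa n^r$. By Lemma \ref{l:rel}(i), there is a relation $P$ on $\Delta\cup\{\omega\}$ of degree at most $n^{1-1/r+o(1)}\leqs n^{0.95}$, and by Lemma \ref{l:transfer} it also holds on $W$. View $P$ as a polynomial in the variable indexed by $\omega$. Its nonzero coefficients do not vanish at $h_\Delta$, so they do not vanish at $\xi_\Delta$. Therefore $\xi_\omega$ is algebraic over $\C(\xi_\Delta)$.

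We have shown that the rank of a subset of $\Om_U$ is at most the dimension of its span, and that a spanning set of $U$ has the same rank as $\Sigma$, namely $10$. Any subset can be enlarged to a spanning set by adding as many points as the codimension of its span. It follows that \emph{the rank of every subset of $\Om_U$ equals the dimension of its span}.

Put $E=\C(W)$. In characteristic zero, elements of $E$ are algebraically independent if and only if their differentials are linearly independent over $E$. Take $a$ and $U_0$ as in Lemma \ref{l:affine}, choose a vector $u$ spanning each $1$-space of $U_0$, and send $\la u\ra$ to the class of $d\xi_{\la a+u\ra}$ modulo $E\,d\xi_{\la a\ra}$. These classes span a $3$-dimensional space over $E$. We obtain an embedding of $\PP^2(\F_q)$ in $\PP^2(E)$ that preserves collinearity and non-collinearity. Its image contains four points in general position, and it contains the intersection of any two distinct lines spanned by its points. So it contains the subplane generated by these four points, which is a copy of $\PP^2(\mathbb Q)$. This is impossible, since the image is finite.
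\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We can now derive a contradiction from Hypothesis \ref{h:seq}, treating the three cases of Proposition \ref{p:reduce} together. Define
\[
\e_1=\min\{\e_0,2^{-j_0}\},\qquad \e_{i+1}=\frac{\e_i}{2j_0},\qquad D_i=\lfloor n^{1-\e_i}\rfloor.
\]
The largest dimension of a $D_i$-envelope is a non-increasing function of $i$ with values in $\{1,\dots,j_0\}$. So it takes the same value $j$ at $i$ and $i+1$ for some $1\leqs i\leqs j_0$, and we may assume that $i$ and $j$ are constant along the sequence. Write
\[
D=D_i,\qquad D'=D_{i+1},\qquad D^*=3j_0ND,\qquad\theta=\e_i/2=j_0\e_{i+1}.
\]
Note that $D=n^{1-2\theta+o(1)}$, that $N^2D^*\leqs D'$, and that $\theta<2^{-j_0}$.

\subsection{An invariant envelope}

\begin{lem}\label{l:unique}
There is a unique $D^*$-envelope $W$ of dimension $j$. It is a $D'$-envelope and an irreducible component of $V_D$, and
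\begin{equation}\label{e:deg}
N^j\deg W\leqs|G|\,n^{\theta-j}.
\end{equation}
Moreover, $j\geqs2$.
\end{lem}

\begin{proof}
A $D'$-envelope of dimension $j$ exists, and it is also a $D^*$-envelope. By the maximality of $j$, every $D^*$-envelope of dimension $j$ is a component of $V_D$.

Suppose that $W\neq W'$ are two such envelopes, with $\deg W\leqs\deg W'$. A polynomial of degree at most $D^*$ vanishing on $W$ vanishes on $Z_0$, and hence on $W'$. So $\Hilb(W\cup W',D^*)=\Hilb(W,D^*)$, and Lemma \ref{l:hilb} gives
\[
2\binom{D^*-ND+j}{j}\leqs\binom{D^*+j}{j}.
\]
But the ratio of these two binomial coefficients is at least $1-jND/D^*\geqs2/3$. This contradiction proves uniqueness.

Similarly, $\Hilb(W,D')=\Hilb(Z_0,D')$. By Lemma \ref{l:hilb}(ii) and \eqref{e:z0},
\[
\deg W\cdot\frac{(D'/2)^j}{j!}\leqs D'N\delta+1.
\]
As $\delta=|G|n^{-1+o(1)}$, we get $\deg W\leqs|G|\,n^{-j+(j-1)\e_{i+1}+o(1)}$, which implies \eqref{e:deg}.

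Finally, if $j=1$ then $W=Z_0$. In this case Lemma \ref{l:hilb}(iii) gives $g(Z)\leqs N^2D\delta=|G|n^{-2\theta+o(1)}$, contrary to \eqref{e:hur}.
\end{proof}

From now on, $W$ denotes this envelope and $E=\C(W)$.

\begin{lem}\label{l:action}
$G$ acts faithfully on $E$ by $\C$-automorphisms, with $\xi_\omega^\sigma=\xi_{\omega^\sigma}$ for all $\omega\in\Om$ and $\sigma\in G$.
\end{lem}

\begin{proof}
Fix $\sigma\in G$ and put $\mathbf y=(\xi_{\omega_1^\sigma},\dots,\xi_{\omega_N^\sigma})$. Let $W_\sigma$ be the closure of the image of the rational map $\mathbf y:W\dashrightarrow\A^N$. On $Z_0$ this map restricts to $\mathbf h^\sigma$, which satisfies the same polynomial equations as $\mathbf h$. Since $N^2D^*\leqs D'$, the two parts of Lemma \ref{l:transfer} show that $Z_0\subseteq W_\sigma\subseteq V_{D^*}$.

Next apply $\sigma$ to the identities in Lemma \ref{l:coords}. By Lemma \ref{l:transfer}, we obtain
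\[
B_\omega(\mathbf y)\neq0,\qquad\xi_{\omega^\sigma}=A_\omega(\mathbf y)/B_\omega(\mathbf y)
\]
for all $\omega$. Thus $\C(\mathbf y)=E$ and $\dim W_\sigma=j$, so $W_\sigma=W$ by Lemma \ref{l:unique}. Therefore $\mathbf y$ is a birational automorphism of $W$, and the displayed formula shows that it sends $\xi_\omega$ to $\xi_{\omega^\sigma}$. The $\xi_\omega$ are distinct and generate $E$, so we have a faithful action.
\end{proof}

In particular, the matroid on $\Om$ is $G$-invariant. Recall that a \emph{flat} is a subset that is maximal among the subsets of its rank.

\begin{lem}\label{l:flat}
Every flat of rank $j-1$ has at most $(2n)^{1-2^{2-j}}$ points.
\end{lem}

\begin{proof}
Let $f_r$ be the largest size of a flat of rank at most $r$. The flats of rank $1$ form a $G$-invariant partition of $\Om$, so $f_1=1$ by primitivity. Let $\Phi$ be a flat of rank $r$ and size $f$, where $2\leqs r\leqs j-1$. Since $\Phi$ is not a block, each point lies in the same number $\rho\geqs2$ of $G$-translates of $\Phi$. There are $\rho n/f$ translates, and each one other than $\Phi$ meets $\Phi$ in at most $f_{r-1}$ points. Counting incidences gives $f(\rho-1)\leqs f_{r-1}\rho n/f$. Hence $f_r^2\leqs2nf_{r-1}$, and the result follows by induction.
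\end{proof}

\subsection{Curves and surfaces}
Let $\Lambda\subseteq\Om$ be independent. Write $E_\Lambda$ for the algebraic closure of $\C(\xi_\Lambda)$ in $E$, put $\nu(\Lambda)=[E_\Lambda:\C(\xi_\Lambda)]$, and let $G^\Lambda$ be the subgroup of $G$ that acts trivially on $E_\Lambda$. Since $G_{(\Lambda)}$ acts on $E_\Lambda$ and fixes $\C(\xi_\Lambda)$, we have
\begin{equation}\label{e:glam}
|G^\Lambda|\geqs\frac{|G|}{n^{|\Lambda|}\,\nu(\Lambda)}.
\end{equation}
Let $F$ be an algebraic closure of $E_\Lambda$. This field is abstractly isomorphic to $\C$, so Lemmas \ref{l:hilb} and \ref{l:surf} apply over it. The geometric generic fibre of $\xi_\Lambda:W\dashrightarrow\A^{|\Lambda|}$ has $\nu(\Lambda)$ irreducible components, which are conjugate subvarieties of $\A^N_F$ of dimension $j-|\Lambda|$. One of them, say $W_\Lambda$, has function field $E\otimes_{E_\Lambda}F$, and $G^\Lambda$ acts faithfully on this field over $F$.

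\begin{lem}\label{l:fibre}
\mbox{}
\begin{itemize}
\item[(i)] If $|\Lambda|=j$, then $\nu(\Lambda)\leqs|G|\,n^{\theta-j}$.
\item[(ii)] If $|\Lambda|=j-1$, then the curve $W_\Lambda$ has geometric genus at most $1$.
\end{itemize}
\end{lem}

\begin{proof}
Away from the zeros of the $B_\omega$, the fibre is cut out in $W$ by the equations $A_\omega=t_\omega B_\omega$ for $\omega\in\Lambda$, where $t_\omega\in F$ is the generic value of $\xi_\omega$. These have degree at most $N$. So if $e=\deg W_\Lambda$, then B\'ezout's inequality and \eqref{e:deg} give
\begin{equation}\label{e:bez}
\nu(\Lambda)\,e\leqs N^{|\Lambda|}\deg W\leqs|G|\,n^{\theta-j}.
\end{equation}
This proves (i).

Now suppose that $|\Lambda|=j-1$. The generic point of $W_\Lambda$ lies over the generic point of $W$, so it lies on no other component of $V_D$. Hence $W_\Lambda$ is a component of the zero set of some polynomials of degree at most $D$. By Lemma \ref{l:hilb}(iii), its genus is at most $NDe=e\,n^{1-2\theta+o(1)}$. On the other hand, \eqref{e:glam} and \eqref{e:bez} give $|G^\Lambda|\geqs e\,n^{1-\theta}$. By Hurwitz's theorem, the genus must be $0$ or $1$.
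\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $j\geqs2$, we can fix an independent set $\Lambda$ of size $j-2$. Put $\Gamma=G^\Lambda$. Choose $a\in\Om$ such that $\Lambda\cup\{a\}$ has rank $j-1$, and let $\Phi$ be the flat of rank $j-1$ containing this set. By Lemma \ref{l:flat} and the inequality $\theta<2^{-j_0}$, we have
\begin{equation}\label{e:phi}
|\Phi|<n^{1-\theta}/J,
\end{equation}
where $J$ is the constant in Lemma \ref{l:surf}.

Let $b\in\Om\setminus\Phi$. Then $\xi_a$ and $\xi_b$ are algebraically independent functions on the surface $W_\Lambda$. By Lemma \ref{l:fibre}(ii), applied to $\Lambda\cup\{a\}$ and $\Lambda\cup\{b\}$, the components of their general fibres have genus at most $1$. So Lemma \ref{l:surf} provides a subgroup $Q\leqs\Gamma$ of index at most $J$ which is nilpotent of class at most $2$.

For every $b\notin\Phi$, the stabilizer $\Gamma_{a,b}$ acts trivially on $E_\Lambda(\xi_a,\xi_b)$. Using Lemma \ref{l:fibre}(i) and \eqref{e:glam}, we get
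\[
|\Gamma_{a,b}|\leqs[E:E_\Lambda(\xi_a,\xi_b)]=\frac{\nu(\Lambda\cup\{a,b\})}{\nu(\Lambda)}\leqs|\Gamma|\,n^{\theta-2}.
\]
Therefore
\begin{equation}\label{e:pair}
|Q:Q_{a,b}|\geqs n^{2-\theta}/J\quad\text{for all }b\notin\Phi.
\end{equation}
In particular $|a^Q|\geqs n^{1-\theta}/J$, so by \eqref{e:phi} there is $\sigma\in Q$ with $b=a^\sigma\notin\Phi$.

Let $R$ be the centre of $Q$. The group $Q_a$ has index at most $n$ in $Q$ and it fixes every point of $a^R$, so \eqref{e:pair} forces $a^R\subseteq\Phi$. For $\tau\in Q_a$ we have
\[
b^\tau=a^{\sigma\tau}=a^{\tau\sigma[\sigma,\tau]}=b^{[\sigma,\tau]}\in b^R.
\]
Thus $|Q_a:Q_{a,b}|\leqs|b^R|=|a^R|\leqs|\Phi|$, and so $|Q:Q_{a,b}|\leqs n|\Phi|$. By \eqref{e:phi}, this contradicts \eqref{e:pair}. We conclude that Hypothesis \ref{h:seq} is false, and the theorem is proved.
\end{proof}

\section{Applications}\label{s:appl}

In this section we prove Corollary \ref{c:gt} and Theorem \ref{t:hit}. We will use the fact that $\gon(X')\leqs\gon(X)$ whenever $X$ covers $X'$ (see \cite[Proposition A.1]{Po}).

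\begin{proof}[Proof of Corollary \ref{c:gt}]
Suppose that $f$ factors as $f_2\circ f_1$. The kernel of $\Mon(f)\to\Mon(f_2)$ is a subdirect product of copies of a normal subgroup of $\Mon(f_1)$, so $T$ is a composition factor of $\Mon(f_1)$ or $\Mon(f_2)$. We may therefore assume that $f$ is indecomposable, of degree $n$ say.

Assume that $T$ is neither cyclic nor alternating. Then $\Mon(f)$ is not exceptional, so Theorem \ref{t:main} gives $n\leqs\max\{n_0,\gon(X)^{1/c}\}$. It remains to check that $P(T)\leqs n$. Choose $M\leqs\Mon(f)$ minimal subject to having $T$ as a quotient, and let $\omega$ be a point moved by $M$. By minimality, the image of $M_\omega$ in $T$ is a proper subgroup, and its index is at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hit}]
The curve $Z/D_y$ has a $k(y)$-point above $y$. By \cite[Proposition 2]{Frey}, a curve over $k$ of gonality greater than $2d$ has only finitely many points of degree at most $d$. Since $G$ has finitely many subgroups, it suffices to prove (i) and (ii) with $D_y$ replaced by any subgroup $L\leqs G$ such that $\gon(Z/L)\leqs2d$.

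First consider (i), and suppose that $M_1\not\leqs LM_2$. Let $M$ be a maximal subgroup of $LM_1$ containing $LM_2$. Then $M_1\not\leqs M$, so the monodromy group of $Z/M\to Z/LM_1$ has a nontrivial normal subgroup which is a quotient of $M_1/M_2$. Hence $T$ is one of its composition factors. As $\gon(Z/M)\leqs2d$, this contradicts Corollary \ref{c:gt} if $C$ is large enough.

Now consider (ii). Let $\Delta$ be an $L$-invariant subset of $\{1,\dots,\ell\}$ of largest size subject to $|\Delta|\leqs2$, and let $A$ be the alternating group on its complement. If $A\leqs L$ then we are done, so assume otherwise and let $M$ be a maximal subgroup of $LA$ containing $L$. The primitive group induced by $LA$ on the cosets of $M$ has $A$ as a normal subgroup, with centralizer of order at most $2$. It is therefore alternating or symmetric with socle $A$, and its degree is at least $\ell-2$. Since $\gon(Z/M)\leqs2d$ and $C$ is large, Theorem \ref{t:main} shows that $M$ stabilizes a set of one or two points outside $\Delta$. By the choice of $\Delta$, it follows that $L$ stabilizes a set of size $3$ or $4$. But the actions of $G$ on sets of these sizes are primitive, non-exceptional and of degree at least $\ell$. A second application of Theorem \ref{t:main} gives $\gon(Z/L)>2d$, which is a contradiction.
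\end{proof}

\end{document}
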